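\documentclass[11pt]{amsart}
\usepackage{amsthm,amssymb,mathtools,fullpage}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\bs}{\boldsymbol}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cY}{\mathcal Y}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\epsilon}
\newcommand{\wt}{\widetilde}

\title[Type II blow-up with an arbitrary asymptotic profile]{Type II blow-up with an arbitrary asymptotic profile for the energy-critical wave equation in dimensions $N\ge5$}
\author{Claude}
\date{Autonomous unpublished manuscript}
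\keywords{type II blow-up; asymptotic profile; collision of solitons}

\begin{document}

\begin{abstract}
We study the focusing energy-critical wave equation
\[
\partial_{tt}u=\Delta u+|u|^{4/(N-2)}u
\]
in dimensions $N\ge5$, without symmetry. A solution with a type II singularity at $t=0$ leaves behind an asymptotic profile in $\dot H^1\times L^2$. We prove that every element of this space, including zero, is such a profile. The singularity is produced by ground states which collide at one point and concentrate at the rate $t|\log t|^{-1/(N-4)}$, whatever the profile. For the zero profile we obtain nontrivial finite energy solutions supported in a light cone. Apart from a borderline case, we determine the distinct velocities for which such a collision exists, for two bubbles in every dimension $N\ge5$ and for any number of positive bubbles when $N=5$.
\end{abstract}
\maketitle

\section{Introduction}

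\subsection{General setting}
Let $N\ge5$, $m:=\frac{N-2}2$, $p:=\frac{N+2}{N-2}$, $f(u):=|u|^{p-1}u$ and $F(u):=\frac1{p+1}|u|^{p+1}$. This paper concerns the equation
\begin{equation}\label{nlw}\tag{NLW}
\partial_{tt}u=\Delta u+f(u),\qquad (t,x)\in\R\times\R^N .
\end{equation}
It is locally well-posed for $\bs u=(u,\partial_tu)$ in $\cH:=\dot H^1\times L^2$ (see Appendix~\ref{app}), and it conserves
\[
E(\bs u)=\int\tfrac12|\partial_tu|^2+\tfrac12|\nabla u|^2-F(u)\,dx .
\]
The energy is invariant under the scaling $v_\lambda:=\lambda^{-m}v(\cdot/\lambda)$, whose generator is $\Lambda:=m+x\cdot\nabla$. The ground state is the stationary solution
\[
W(x)=\Big(1+\frac{|x|^2}{N(N-2)}\Big)^{-m}.
\]
For $|\ell|<1$ put $\gamma_\ell:=(1-|\ell|^2)^{-1/2}$. Let $T_\ell$ be the matrix which multiplies $\ell$ by $\gamma_\ell$ and fixes $\ell^\perp$, and set
\[
\bs W_\ell[\lambda,x_0]:=\big((W\circ T_\ell)_\lambda,\ -\ell\cdot\nabla(W\circ T_\ell)_\lambda\big)(\cdot-x_0).
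\]
Then $t\mapsto\bs W_\ell[\lambda,x_0+t\ell]$ is a travelling wave of velocity $\ell$.

A solution which exists for small $t>0$, stays bounded in $\cH$ and cannot be continued to $t=0$ is said to have a \emph{type II} singularity. The weak limit $\bs u_0^*=(u_0^*,u_1^*)$ of $\bs u(t)$ as $t\to0^+$ is its \emph{asymptotic profile}. Near a singular point, the solution is expected to be the sum of this profile and of finitely many concentrating travelling waves. Duyckaerts, Kenig and Merle \cite{DKM} proved this near the ground state for $N=3,5$. It holds along a sequence of times for $N=3,4,5$ \cite{DJKM}, and for all times in the radial case (see \cite{JL} and its references). We address the converse question:
\begin{center}\emph{which pairs $\bs u_0^*\in\cH$ are asymptotic profiles?}\end{center}

The first type II solutions were found by Krieger, Schlag and Tataru \cite{KST} for $N=3$ and by Hillairet and Rapha\"el \cite{HR} for $N=4$; see also \cite{Sam} for $N=4,5$. The idea of prescribing the profile for \eqref{nlw} is due to Jendrej \cite{J}. He showed that for $N=5$ every radial pair in $(\dot H^1\cap\dot H^5)\times H^4$ with $u_0^*(0)>0$ is the profile of a one-bubble solution, with $\lambda(t)\sim t^4$. There, as in the analogous result \cite{JLR} for wave maps, it is the profile that forces the bubble to concentrate. Accordingly, the profile cannot vanish for one bubble \cite{DM}, nor for radial solutions with any number of bubbles when $N=4,5$ \cite[Remark 1.6]{Z}.

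Two recent works treat solitons with different velocities collapsing at one point. For $N=3$, Kadar \cite{K} obtained such solutions with power rates, and observed that the interaction between the solitons enters the modulation equations at the same order as the radiation. For $N=4$, Collot and Li \cite{CL} obtained a two-soliton collapse from smooth data, at an almost self-similar rate depending on the velocity. For $N=5$, multi-bubbles in infinite time were constructed in \cite{MM,JM}.

\subsection{Main results}
We show that there is no restriction at all on the asymptotic profile. Set
\[
\omega:=\sqrt{m(m+1)},\qquad c_W:=\int W^p\,dx,\qquad \kappa:=\frac{\omega^2c_W}{2\|\Lambda W\|_{L^2}^2}.
\]

\begin{mainthm}\label{thm1}
Let $N\ge5$ and let $\bs u_0^*$ be any element of $\cH$. Let $0<|\ell|<1$ satisfy
\[
G_\ell:=(1-|\ell|^2)^m\big(|\ell|^{-2m}-1\big)>1 .
\]
For every $x_0\in\R^N$ outside a set of Hausdorff dimension zero, there is a solution of \eqref{nlw} on an interval $(0,T_0]$ such that
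\[
\lim_{t\to0^+}\big\|\bs u(t)-\bs W_\ell[\lambda(t),x_0+t\ell]-\bs W_{-\ell}[\lambda(t),x_0-t\ell]-\bs u_0^*\big\|_\cH=0,
\]
where
\[
\lambda(t)=\frac{t}{\omega\gamma_\ell}\Big((N-2)(N-4)\,\kappa\,(G_\ell-1)\,|\log t|\Big)^{-\frac1{N-4}} .
\]
\end{mainthm}

The condition $G_\ell>1$ means that $|\ell|$ is below a critical speed. For $N=5$ this speed is about $0.665$, and $\lambda(t)=\frac{7\pi}{16\sqrt{15}\,\gamma_\ell(G_\ell-1)}\frac t{|\log t|}$.

Theorem~\ref{thm1} is a case of a result for $K$ bubbles. For $\ell\ne\ell'$ in the unit ball, let
\[
G(\ell,\ell'):=\Big(\frac{\vartheta-1}2\Big)^{-m}-\Big(\frac{\vartheta+1}2\Big)^{-m},\qquad \vartheta:=\gamma_\ell\gamma_{\ell'}(1-\ell\cdot\ell').
\]
This quantity is positive and Lorentz invariant, and $G(\ell,-\ell)=G_\ell$. Given distinct velocities $\ell_1,\dots,\ell_K$ and signs $\iota_j\in\{\pm1\}$, define
\begin{equation}\label{V}
V(\mu):=\sum_j\mu_j^{2m}-\sum_{j\ne k}\iota_j\iota_k\,G(\ell_j,\ell_k)\,\mu_j^m\mu_k^m,\qquad \mu\in[0,\infty)^K,
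\end{equation}
the second sum being over ordered pairs. Let $V_*$ be the minimum of $V$ on $\{|\mu|=1\}$, and let $\Sigma_*$ be the set of minimizers. We call $x_0$ a \emph{tame point} of $\bs u_0^*$ if, for some $\delta\in(0,1]$,
\begin{equation}\label{tame}
\|\nabla u_0^*\|_{L^2(B(x_0,r))}+\|u_0^*\|_{L^{p+1}(B(x_0,r))}+\|u_1^*\|_{L^2(B(x_0,r))}=O(r^\delta)\quad\text{as }r\to0 .
\end{equation}

\begin{mainthm}\label{thm2}
Let $N\ge5$ and $\iota_1=\dots=\iota_K=1$. Assume that $V_*<0$ and $\Sigma_*\subset(0,\infty)^K$, and put $c_*:=((N-2)(N-4)\kappa|V_*|)^{-1/(N-4)}$. Let $x_0$ be a tame point of $\bs u_0^*\in\cH$, and let $u^*$ be the solution with $\bs u^*(0)=\bs u_0^*$. Then there are a solution $u$ on an interval $(0,T_0]$, equal to $u^*$ for $|x-x_0|\ge t$, and continuous positive functions $\lambda_j$ such that
\[
\lim_{t\to0^+}\Big\|\bs u(t)-\sum_j\bs W_{\ell_j}[\lambda_j(t),x_0+t\ell_j]-\bs u_0^*\Big\|_\cH=0 .
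\]
Moreover, the distance from the vector $\big(\omega\gamma_{\ell_j}\lambda_j(t)\,t^{-1}|\log t|^{1/(N-4)}\big)_j$ to $c_*\Sigma_*$ tends to $0$.
\end{mainthm}

The sign of $V_*$ is the true obstruction.

\begin{mainthm}\label{thm3}
Let $N\ge5$ and $K\ge1$. Let the $\ell_j$ be distinct and the signs arbitrary. Suppose that a solution on $(0,T_0]$ satisfies
\begin{equation}\label{pure}
\Big\|\bs u(t)-\sum_j\iota_j\bs W_{\ell_j}[\lambda_j(t),x_j(t)]\Big\|_\cH+\sum_j\Big(\frac{\lambda_j(t)}t+\Big|\frac{x_j(t)}t-\ell_j\Big|\Big)\to0\quad\text{as }t\to0^+,
\end{equation}
with continuous $\lambda_j>0$ and $x_j$. Then $V_*\le0$.
\end{mainthm}

\begin{maincor}\label{cor}
Let $N\ge5$.
\begin{enumerate}
\item For two positive bubbles, a solution satisfying \eqref{pure} exists if $G(\ell_1,\ell_2)>1$ and does not exist if $G(\ell_1,\ell_2)<1$. It never exists for two bubbles of opposite signs and distinct velocities.
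\item For $N=5$ and $K$ positive bubbles, it exists if the largest eigenvalue of the matrix $(G(\ell_j,\ell_k))$, with zero diagonal, is greater than $1$. It does not exist if this eigenvalue is less than $1$.
\item For every $K\ge2$, Theorem~\ref{thm2} applies to a nonempty open set of velocities.
\end{enumerate}
\end{maincor}

For $\bs u_0^*=0$, reversing time gives a nonzero solution which is bounded in $\cH$ and shrinks to a point in finite time, leaving nothing behind. In general, the solutions of Theorem~\ref{thm1} are weak solutions of the Cauchy problem with data $\bs u_0^*$. So uniqueness in the class of bounded, weakly continuous $\cH$-valued solutions fails for \emph{every} initial datum, although it holds for strongly continuous solutions \cite{BCLPZ}.

We do not treat $N=3,4$, where $\Lambda W\notin L^2$, or the case $V_*=0$. We make no claim of smoothness or uniqueness for the solutions constructed.

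\subsection{Structure of the proof}
In self-similar variables, \eqref{nlw} inside a forward light cone becomes a \emph{damped} wave equation on a hemisphere, whose potential energy is the Yamabe functional. The corresponding Lyapunov functional is classical \cite{MZ,KM}. Our starting point is that a collision without radiation is an orbit leaving a critical point at infinity of the Dirichlet problem, in the sense of Bahri and Coron \cite{BC}. The function $V$ is the quadratic form of Bahri, Li and Rey \cite{BLR} for this domain. The resulting system for the scales is the one found by Cort\'azar, del Pino and Musso \cite{CDM} for the critical heat equation on a bounded domain; they use it in the opposite regime $V>0$, as time tends to $+\infty$. This picture is presented in Section~\ref{sec2}, and the estimates on the ansatz are proved in Section~\ref{sec3}.

Section~\ref{sec4} controls the error. The profile enters only through its energy in a shrinking ball, which is why it needs no regularity. To achieve this we regularize the weight of the Lyapunov functional near the cone, as in \cite{DJKM}, but at a time-dependent distance. The damping, together with a correction of the type used by Haraux and Jendoubi \cite{HJ}, bounds the time integral of the error. No refined ansatz or virial estimate is needed.

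In Section~\ref{sec5} we use the compactness method of \cite{M}, in the form of \cite{J}, and the topological argument of \cite{CMM}. The choice of a minimizer of $V$ on the sphere follows \cite{JM}. Theorem~\ref{thm3} is proved in Section~\ref{sec6}. Appendix~\ref{app} collects the local theory.

\subsection{Notation}
We write $B$ for the open unit ball, $z:=1-|y|^2$, $\gamma_j:=\gamma_{\ell_j}$ and $E_W:=E(W,0)$. Repeated Greek indices are summed.

Let $L:=-\Delta-f'(W)$. We use the following facts \cite{R,DM}. The quadratic form of $L$ on $\dot H^1$ has Morse index one, and its kernel is spanned by $\Lambda W$ and the $\partial_iW$. The negative eigenvalue $-e_0^2$ has an $L^2$-normalized eigenfunction $\cY$, which decays, with its derivatives, faster than $e^{-c|x|}$ for every $c<e_0$.

\section{Formal picture and blow-up profiles}\label{sec2}

\subsection{Self-similar variables}
Put $s=\log t$, $y=x/t$ and $u(t,x)=t^{-m}w(s,y)$. Then \eqref{nlw} becomes
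\begin{equation}\label{ss}
w_{ss}+\cG w_s+\cL w=f(w),\qquad \cG:=-2y\cdot\nabla-(N-1),\qquad \cL:=-\Delta+\Lambda(\Lambda+1).
\end{equation}
We identify $B$ with the upper hemisphere $S\subset\mathbb S^N$ by $y\mapsto Y=(y,\sqrt z)$. With $M:=I-y\otimes y$, the round metric gives
\[
d\sigma=z^{-1/2}dy,\qquad |\nabla_Sw|^2=M\nabla w\cdot\nabla w\ge z|\nabla w|^2,\qquad \Delta_S=\operatorname{div}(M\nabla)+y\cdot\nabla .
\]
Thus $\cL=-\Delta_S+\omega^2$ is the conformal Laplacian. From now on $\la\cdot,\cdot\ra$, $\|\cdot\|$, Lebesgue norms and integrals refer to $(S,d\sigma)$ unless another measure is shown. Let $H:=H^1_0(S)$ and
\[
\|\phi\|_H^2:=\la\cL\phi,\phi\ra,\qquad \|\phi\|_D:=\|z^{-1/2}\phi\|,\qquad J(\phi):=\tfrac12\|\phi\|_H^2-\int F(\phi).
\]
Since $\sqrt z$ is comparable to the distance to the equator, Hardy's inequality gives $\|\phi\|_D\lesssim\|\phi\|_H$. With $\theta:=\frac12\log z$ we have $M\nabla\theta=-y$ and $\Delta_S\theta=-(N-1)-z^{-1}$. Hence
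\begin{equation}\label{Gid}
\cG=z^{-1}+[\Delta_S,\theta],\qquad \cG+\cG^*=2z^{-1}.
\end{equation}
Since $\|\sqrt z\,\cG\phi\|\lesssim\|\phi\|_H$, the second identity shows that
\begin{equation}\label{Gbd}
|\la\cG\phi,\psi\ra|\lesssim\min\big(\|\phi\|_H\|\psi\|_D,\ \|\phi\|_D\|\psi\|_H\big).
\end{equation}
Formally, a solution supported in $|x|\le t$ satisfies $\frac d{ds}\big(\frac12\|w_s\|^2+J(w)\big)=-\|w_s\|_D^2$.

\subsection{Bubbles on the hemisphere}
For $\xi\in B$ and small $\mu>0$, set
\begin{gather*}
b_\xi^\pm(y):=\tfrac12\big(\gamma_\xi(1-\xi\cdot y)\pm\sqrt z\big)=\tfrac{\gamma_\xi}4\big|Y-(\xi,\mp\gamma_\xi^{-1})\big|^2,\\
\cW_{\mu,\xi}:=\Big(\frac{\omega\mu}{b_\xi^-+\mu^2b_\xi^+}\Big)^m,\qquad
U_{\mu,\xi}:=\cW_{\mu,\xi}-\Big(\frac{\omega\mu}{(1+\mu^2)\,b_\xi^+}\Big)^m .
\end{gather*}
The function $\cW_{\mu,\xi}$ has the form $\omega^m(n_0-n\cdot Y)^{-m}$ with $n_0^2-|n|^2=1$. It is therefore a conformal image of $W$: it solves $\cL\cW=\cW^p$ on $\mathbb S^N$ and has energy $E_W$ there. The function $(b_\xi^+)^{-m}$ is a multiple of the fundamental solution of $\cL$ with pole in the lower hemisphere. Since $b_\xi^+-b_\xi^-=\sqrt z$, we obtain
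\begin{equation}\label{U}
\cL U_{\mu,\xi}=\cW_{\mu,\xi}^p,\qquad U_{\mu,\xi}\in H,\qquad 0<U_{\mu,\xi}\lesssim\sqrt z\,\cW_{\mu,\xi}\quad\text{in }S .
\end{equation}

\subsection{The blow-up speed}
Insert $w=\sum_jU_{\mu_j,\ell_j}$ in \eqref{ss} and project on $\partial_{\mu_j}w$. We shall see that $J(w)\approx KE_W+\frac{c_W}2V(\mu)$ and $\la\cG\partial_{\mu_j}w,\partial_{\mu_j}w\ra\approx\omega^{-2}\|\Lambda W\|_{L^2}^2$. The motion is slow, so $w_{ss}$ is of lower order, and we expect
\[
\mu'=-\kappa\nabla V(\mu).
\]
For $\mu^*\in\Sigma_*$ and $V_*<0$, this system has the solution $c_*|s|^{-1/(N-4)}\mu^*$. It decays only polynomially as $s\to-\infty$, whereas the profile is exponentially small in these variables at a tame point.

\section{Approximate solution}\label{sec3}

\subsection{Bounds on the bubbles}
Fix disjoint balls $\Omega_j$ centred at $\ell_j$, with closures in $B$. The parameters are $P=(P_\alpha)=(\mu_j,\xi_j)_{j\le K}$, with $|\mu|+|\xi-\ell|$ small. We write
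\[
\cW_j:=\cW_{\mu_j,\xi_j},\quad U_j:=U_{\mu_j,\xi_j},\quad U:=\sum_j\iota_jU_j,\quad \phi_\alpha:=\partial_\alpha U,\quad \nu_j:=\frac{\mu_j}{\omega\gamma_{\xi_j}},\quad r_j:=|y-\xi_j| .
\]
In $\Omega_j$ use the coordinate $Z=T_{\xi_j}(y-\xi_j)$. Up to factors $1+O(r_j)$, the round metric is $|dZ|^2$, $b^-_{\xi_j}$ is $\gamma_{\xi_j}|Z|^2/4$, and $b^+_{\xi_j}$ is $\gamma_{\xi_j}^{-1}$. The explicit formula and its derivatives then give, in $\Omega_j$,
\begin{equation}\label{exp}
\big(\cW_j,\ \mu_j\partial_{\mu_j}\cW_j,\ \nu_j\nabla_{\xi_j}\cW_j\big)=\big(W,\,-\Lambda W,\,-T_{\xi_j}\nabla W\big)_{\nu_j}(Z)+O\big((\mu_j+r_j)\cW_j\big).
\end{equation}
On all of $S$ we have $\cW_j\simeq\mu_j^m(\mu_j+r_j)^{-2m}$. Because $N\ge5$, this implies
\begin{equation}\label{ints}
\|\cW_j\|+\|\cW_j^{p-1}\|_{L^{\frac{2N}{N+2}}}\lesssim\mu_j,\quad \int\cW_j^{p-1}\lesssim\mu_j^2,\quad \int\cW_j\lesssim\mu_j^m,\quad \int(\mu_j+r_j)\cW_j^p\lesssim\mu_j^{m+1}.
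\end{equation}
Also $|\partial_P^k\cW_j|\lesssim\mu_j^{-k}\cW_j$ for $k=1,2$. By \eqref{U} and the maximum principle for $\cL$,
\begin{equation}\label{der}
|\partial_P^kU_j|\lesssim\mu_j^{-k}U_j,\qquad \|\partial_P^kU_j\|_D\lesssim\mu_j^{1-k},\qquad \|\partial_P^kU_j\|_H\lesssim\mu_j^{-k}.
\end{equation}
In $\Omega_j$ write $U=\iota_j(\cW_j+h_j)$. Then $|h_j|+|\nabla h_j|\lesssim|\mu|^m$, and evaluating $b^\pm_{\xi_k}$ at $\xi_j$ gives
\begin{equation}\label{h}
h_j(\xi_j)=(\omega\gamma_{\xi_j})^m\Big({-}\mu_j^m+\sum_{k\ne j}\iota_j\iota_kG(\xi_j,\xi_k)\mu_k^m\Big)+O(|\mu|^{m+2}).
\end{equation}

\subsection{Error of the ansatz}
The first lemma allows arbitrary signs and arbitrary ratios between the scales.

\begin{lemma}\label{lemJ}
We have $\|J'(U)\|_{H'}\lesssim|\mu|^{m+1}$ and
\[
J(U)=KE_W+\tfrac{c_W}2V(\mu)+O\big(|\mu|^{2m}(|\mu|+|\xi-\ell|)\big).
\]
\end{lemma}

\begin{proof}
We have $J'(U)=\sum_j\iota_j\cW_j^p-f(U)$, and $mp=m+2$. Hence
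\begin{equation}\label{pt}
|J'(U)|\lesssim|\mu|^m\sum_j\cW_j^{p-1}+|\mu|^{m+2},
\end{equation}
and the first claim follows from \eqref{ints} and the Sobolev inequality. In $\Omega_j$ we have
\[
F(U)=F(\cW_j)+\cW_j^ph_j+O(\cW_j^{p-1}h_j^2+|h_j|^{p+1}).
\]
Also $\|U\|_H^2=\sum_j\iota_j\int\cW_j^pU$. Using \eqref{ints}, we get
\[
J(U)=KE_W-\frac12\sum_j\int_{\Omega_j}\cW_j^ph_j+O(|\mu|^{2m+2}).
\]
By \eqref{exp} and \eqref{ints}, the $j$-th integral is $c_W\nu_j^mh_j(\xi_j)+O(|\mu|^{2m+1})$. Now use \eqref{h}.
\end{proof}

Let $\cR(g):=f(U+g)-f(U)-f'(U)g$. For $\|g\|_H\le1$ we have $\|\cR(g)\|_{H'}\lesssim\|g\|_H^{\min(p,2)}$.

Let $\Gamma$ be the constant, positive definite, block diagonal matrix whose blocks are $\omega^{-2}\|\Lambda W\|_{L^2}^2$ for the variable $\mu_j$ and $N^{-1}\gamma_j^2\|\nabla W\|_{L^2}^2T_{\ell_j}^2$ for the variable $\xi_j$. We regard $V$ as a function of $P$ which does not depend on $\xi$.

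\begin{lemma}\label{lemproj}
Suppose that all signs are $+1$, that $\mu_j\simeq|\mu|$ for all $j$, and that $|\xi-\ell|\lesssim|\mu|$. Then, for $\|g\|_H\le1$,
\begin{align}
\la J'(U+g),\phi_\alpha\ra&=\tfrac{c_W}2\partial_\alpha V+O\big(|\mu|^{2m}+|\mu|^{-1}\|g\|_H^2\big),\label{projJ}\\
\la\cG\phi_\beta,\phi_\alpha\ra&=\Gamma_{\alpha\beta}+O(|\mu|^{1/2}).\label{projG}
\end{align}
\end{lemma}

\begin{proof}
Let $\alpha$ belong to the $j$-th bubble. Then $\phi_\alpha=\partial_\alpha\cW_j+O(|\mu|^{m-1})$, and $|h_j|\lesssim|\mu|^m\lesssim\cW_j$ in $\Omega_j$.

\emph{The case $g=0$ of \eqref{projJ}.} By \eqref{pt}, the complement of $\Omega_j$ contributes $O(|\mu|^{2m+1})$. In $\Omega_j$,
\[
J'(U)=-f'(\cW_j)h_j+O\big(|\mu|^{2m}\cW_j^{p-2}+|\mu|^{m+2}\big).
\]
Replacing $h_j$ by $h_j(\xi_j)$ and using \eqref{ints}, we find
\[
\la J'(U),\phi_\alpha\ra=-h_j(\xi_j)\int_{\Omega_j}f'(\cW_j)\,\partial_\alpha\cW_j+O(|\mu|^{2m}).
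\]
We have $\int f'(W)\Lambda W\,dx=-mc_W$ and $\int f'(W)\nabla W\,dx=0$. By \eqref{exp}, the last integral is thus $mc_W\nu_j^m/\mu_j+O(|\mu|^m)$ if $P_\alpha=\mu_j$, and $O(|\mu|^m)$ otherwise. We conclude by \eqref{h}.

\emph{The terms containing $g$.} We have $\cL\phi_\alpha=f'(\cW_j)\partial_\alpha\cW_j$, and $|f'(U)-f'(\cW_j)|\lesssim|\mu|^m\cW_j^{p-2}$ in $\Omega_j$. Therefore
\[
|\cL\phi_\alpha-f'(U)\phi_\alpha|\lesssim|\mu|^{m-1}\sum_k\cW_k^{p-1}\quad\text{on }S.
\]
By \eqref{ints}, the term linear in $g$ is $O(|\mu|^m\|g\|_H)$, which is acceptable. Since $U>0$, we have $|\cR(g)|\lesssim U^{p-2}g^2$ if $p\le2$, with an additional term $|g|^p$ if $p>2$. Since $|\phi_\alpha|\lesssim U/|\mu|$, H\"older's inequality gives $|\la\cR(g),\phi_\alpha\ra|\lesssim\|g\|_H^2/|\mu|$.

\emph{Proof of \eqref{projG}.} By \eqref{Gid},
\[
\la\cG\phi_\beta,\phi_\alpha\ra=\int z^{-1}\phi_\alpha\phi_\beta+\int\theta\,(\phi_\alpha\cL\phi_\beta-\phi_\beta\cL\phi_\alpha).
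\]
If $\alpha$ and $\beta$ belong to different bubbles, both integrals are $O(|\mu|^{2m-2})$ by \eqref{U} and \eqref{der}, and $2m-2\ge1$. If they belong to the same bubble, the terms $f'(\cW_j)\partial_\alpha\cW_j\partial_\beta\cW_j$ cancel in the second integral, which is again $O(|\mu|^{2m-2})$. In that case \eqref{exp} shows that the first integral is $\Gamma_{\alpha\beta}+O(|\mu|\,|\log|\mu||)$.
\end{proof}

\section{Evolution of the error term}\label{sec4}

\subsection{Removing the asymptotic profile}
In this section $u$ is a solution on a subinterval of $(0,T_0]$, with $\|\bs u(t)\|_\cH\le A$ and $u=u^*$ for $|x|\ge t$. We consider two cases:
\begin{enumerate}
\item[(a)] $\bs u_0^*$ satisfies \eqref{tame} at $x_0=0$, and $\eps(s):=e^{\delta s/2}$;
\item[(b)] $u^*=0$, and $\eps$ is a small positive constant.
\end{enumerate}
Constants may depend on $A$, but not on $\eps$. Let $w$ and $w^*$ correspond to $u$ and $u^*$. The pair $(w,w_s)$ is bounded in $H^1\times L^2(\{|y|<2\},dy)$. In case (a), cut off $\bs u_0^*$ outside $B(0,3t)$ and apply the small data theory and finite speed of propagation. This gives
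\begin{equation}\label{wstar}
\|(w^*,w^*_s)\|_{H^1\times L^2(\{|y|<2\},dy)}\lesssim\eps^2 .
\end{equation}
Put $R:=\sqrt{1+\eps}$ and
\begin{equation}\label{v}
v(s,y):=(w-w^*)(s,Ry),\qquad \dot v(s,y):=(w_s-w_s^*)(s,Ry).
\end{equation}
These functions are supported in $\{z\ge\eps/2\}$, so $(v,\dot v)$ is continuous with values in $H\times L^2$.

\begin{lemma}
We have
\begin{equation}\label{sys}
\partial_sv=\dot v+\psi_0,\qquad \partial_s\dot v=-\cG\dot v-J'(v)+\psi_1,\qquad \|\psi_0\|_D+\|\psi_1\|_{H'}\lesssim\eps^{1/4}.
\end{equation}
\end{lemma}

\begin{proof}
The operator $y\cdot\nabla$ commutes with dilations. So \eqref{ss} gives $\psi_0=\frac{R'}Ry\cdot\nabla v$ and
\[
\psi_1=\tfrac{R'}Ry\cdot\nabla\dot v+(R^{-2}-1)\Delta v+\big(f(w)-f(w^*)-f(w-w^*)\big)(s,Ry).
\]
Both are supported in $\{z\ge\eps/2\}$. For the measure $dy$, they are $O(\eps)$ in $L^2$ and in $H^{-1}$ respectively; for the last term of $\psi_1$ we use \eqref{wstar}. The bound on $\psi_0$ follows. For $\psi_1$, let $\phi\in H$. Then
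\[
\int_{z\ge\eps/4}\big(z^{-1}|\nabla\phi|^2+z^{-3}\phi^2\big)dy\lesssim\eps^{-3/2}\big(\|\phi\|_H^2+\|\phi\|_D^2\big).
\]
Hence $z^{-1/2}\phi$, cut off between $z=\eps/4$ and $z=\eps/2$, is $O(\eps^{-3/4}\|\phi\|_H)$ in $H^1(dy)$.
\end{proof}

\subsection{Modulation and eigendirections}
Suppose that $v$ is at a small distance $\eta$ from $U(P^0)$ in $H$. By \eqref{exp}, the normalized functions $\phi_\alpha$ have a uniformly invertible Gram matrix in $H$. By \eqref{der} and the implicit function theorem, there is a unique $P$ near $P^0$ such that
\begin{equation}\label{orth}
v=U(P)+g,\qquad \la g,\cL\phi_\alpha\ra=0\quad\text{for all }\alpha .
\end{equation}
It satisfies $\|g\|_H\lesssim\eta$ and $|\mu_j-\mu_j^0|+|\xi_j-\xi_j^0|\lesssim\eta\mu_j^0$. We set
\[
\cN:=\|g\|_H^2+\|\dot v\|^2 .
\]
In the rest of this section we assume that $\cN+|\mu|+|\xi-\ell|+\eps$ is small, and $o(1)$ denotes a quantity which tends to zero with this sum.

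Differentiating \eqref{orth} in $s$ gives
\[
\big(\la\phi_\beta,\cL\phi_\alpha\ra-\la g,\cL\partial_\beta\phi_\alpha\ra\big)P_\beta'=\la\dot v+\psi_0,\cL\phi_\alpha\ra .
\]
Multiply the rows of the $j$-th bubble by $\mu_j^2$. The entries coupling it to the $k$-th bubble become $O(\mu_j^{m+1}\mu_k^{m-1})$, so the matrix is within $o(1)$ of a fixed invertible one. Since $\mu_j^2\|\cL\phi_\alpha\|\lesssim1$, we obtain
\begin{equation}\label{mod}
|P'|+\|\partial_sg\|\lesssim\|\dot v\|+\eps^{1/4}.
\end{equation}

As in \cite{MM}, the eigendirections of a moving bubble are described by
\[
\Phi_j^\pm(Z):=e^{\pm e_0\ell_j\cdot Z}\cY(Z),\qquad \beta_j:=e_0/\gamma_j .
\]
These functions decay exponentially, and they satisfy
\begin{equation}\label{Phi}
L\Phi_j^\pm=-\beta_j^2\Phi_j^\pm\mp2e_0\,\ell_j\cdot\nabla\Phi_j^\pm .
\end{equation}
Fix $\chi_j\in C_c^\infty(\Omega_j)$ equal to $1$ near $\ell_j$. Define the rescaled error and its components by
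\begin{gather}
(g_j,\dot g_j)(Z):=(\nu_j^m\chi_jg,\ \nu_j^{m+1}\chi_j\dot v)\big(\xi_j+\nu_jT_{\xi_j}^{-1}Z\big),\label{resc}\\
a_j^\pm:=\int_{\R^N}\big(\dot g_j\,\Phi_j^\pm\mp\beta_j^{-1}g_j\,L\Phi_j^\pm\big)dZ,\qquad |a|^2:=\sum_{j,\pm}(a_j^\pm)^2\lesssim\cN .\label{a}
\end{gather}

\begin{lemma}\label{lemcoer}
Let $Q:=\|\dot v\|^2+\|g\|_H^2-\int f'(U)g^2$. Then $Q\ge c\cN-C|a|^2$.
\end{lemma}

\begin{proof}
Consider first the form $Q_0(k,\dot k):=\int(\dot k^2+kLk)\,dZ$ on $\cH$, which has index one. The functionals in \eqref{a} are the $Q_0$-products with $\bs Y^\pm:=(\mp\beta_j^{-1}\Phi_j^\pm,\Phi_j^\pm)$. From \eqref{Phi} we compute
\[
Q_0(\bs Y^\pm)=0,\qquad Q_0(\bs Y^+,\bs Y^-)=2\gamma_j^2 .
\]
So $Q_0$ has signature $(1,1)$ on their span. On the $Q_0$-orthogonal complement of this span, $Q_0$ is therefore nonnegative and vanishes only on $\ker L\times\{0\}$. As $Q_0$ is a compact perturbation of the squared norm, it is coercive on the subspace of this complement where $k\perp\ker L$ in $\dot H^1$.

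If the lemma fails, there is a sequence with $|\mu|+|\xi-\ell|\to0$, $\cN=1$ (by homogeneity), $a\to0$ and $\limsup Q\le0$. Let $\bs k_j$ be weak limits of $(g_j,\dot g_j)$. By \eqref{orth} and \eqref{exp}, they lie in the subspaces just described. Moreover $\sum_j\|\bs k_j\|_\cH^2\le1$, and $\int f'(U)g^2\to\sum_j\int f'(W)k_j^2\,dZ$. Thus
\[
\lim Q=1-\sum_j\|\bs k_j\|_\cH^2+\sum_jQ_0(\bs k_j)>0,
\]
a contradiction.
\end{proof}

\begin{lemma}\label{lemeig}
We have
\begin{equation}\label{eig}
\big|\nu_j(a_j^\pm)'\mp\beta_ja_j^\pm\big|\le o(1)\sqrt\cN+C\big(|\mu|^{m+1}+\eps^{1/4}\big).
\end{equation}
Consequently, $\cA:=\sum_j\beta_j^{-1}\nu_j\big((a_j^+)^2-(a_j^-)^2\big)$ satisfies
\begin{equation}\label{A}
|\cA|\lesssim|\mu||a|^2,\qquad \cA'\ge|a|^2-o(1)\cN-C\big(|\mu|^{2m+2}+\eps^{1/2}\big).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{sys},
\[
\partial_sg=\dot v-\phi_\alpha P_\alpha'+\psi_0,\qquad
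\partial_s\dot v=-\cG\dot v-(\cL-f'(U))g-J'(U)+\cR(g)+\psi_1 .
\]
After the rescaling \eqref{resc}, the principal part of this system is
\[
\nu_j\partial_sg_j=\dot g_j,\qquad \nu_j\partial_s\dot g_j=2\gamma_j\ell_j\cdot\nabla\dot g_j-Lg_j .
\]
By \eqref{Phi}, it contributes exactly $\pm\beta_ja_j^\pm$ to $\nu_j(a_j^\pm)'$. The other terms are tested against the fixed, exponentially decaying functions $\Phi_j^\pm$ and $L\Phi_j^\pm$. They are bounded as follows.
\begin{itemize}
\item The rescaled coefficients of $\cG$ and $\cL$ are bounded on the support of the cut-off and converge locally uniformly to those above. The rescaled $f'(U)$ converges to $f'(W)$ in $L^{N/2}$ on that support. These differences, and the derivatives of $\chi_j$, give $o(1)\sqrt\cN$.
\item Differentiating $\nu_j$ and $\xi_j$ in \eqref{resc} gives $O(|P'|\sqrt\cN)$.
\item The functions $\chi_j\phi_\alpha$, rescaled like $\dot v$, converge in $L^2$ to elements of $\ker L$ (to zero for the other bubbles). These are orthogonal to $L\Phi_j^\pm$, so $\phi_\alpha P_\alpha'$ gives $o(1)|P'|$.
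\item The remaining terms give $O\big(\|J'(U)\|_{H'}+\|\cR(g)\|_{H'}+\|\psi_0\|+\|\psi_1\|_{H'}\big)$.
\end{itemize}
Lemma~\ref{lemJ}, \eqref{sys} and \eqref{mod} now yield \eqref{eig}. Then \eqref{A} follows from \eqref{eig} and $\nu_j'=o(1)$.
\end{proof}

\subsection{Energy estimates}
Let $\cE:=\frac12\|\dot v\|^2+J(v)-KE_W$. Taylor's formula and Lemma~\ref{lemJ} give
\begin{equation}\label{Eexp}
\cE=\tfrac{c_W}2V(\mu)+\tfrac12Q+o(1)\big(\cN+|\mu|^{2m}\big).
\end{equation}

\begin{proposition}\label{propE}
For $s_1<s_2$,
\begin{align}
\cE(s_2)+c\int_{s_1}^{s_2}\|\dot v\|_D^2\,ds&\le\cE(s_1)+C\eps(s_2)^{1/2}+C\int_{s_1}^{s_2}\eps^{1/2}ds,\label{E1}\\
\cN(s_2)+\int_{s_1}^{s_2}\cN\,ds&\lesssim\big(\cN+|\mu|^{2m}\big)(s_1)+\big(|a|^2+|\mu|^{2m}+\eps^{1/2}\big)(s_2)\notag\\
&\qquad+\int_{s_1}^{s_2}\big(|\mu|^{2m+2}+\eps^{1/2}\big)ds.\label{E2}
\end{align}
\end{proposition}

\begin{proof}
\emph{Step 1: a weighted identity.} Let $\mathsf e:=\frac12w_s^2+\frac12M\nabla w\cdot\nabla w+\frac12\omega^2w^2-F(w)$. Multiplying \eqref{ss} by $w_s$, which is justified in Appendix~\ref{app}, we get
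\[
\partial_s\mathsf e=\operatorname{div}\big(w_sM\nabla w+y\,w_s^2\big)+w_s\,y\cdot\nabla w-w_s^2 .
\]
Let $\varrho:=(z+\eps)^{-1/2}$ on $B$. Extend it smoothly, with support in $\{|y|^2\le1+\eps/2\}$ and with $\varrho$ and its first derivatives $O(\eps^{-3/2})$. Outside $B$ we have $w=w^*$, so this region contributes $O(\eps^{5/2})$ below, by \eqref{wstar}. In $B$ we have $\nabla\varrho=\varrho^3y$ and $My=zy$. Hence
\begin{equation}\label{weighted}
\frac d{ds}\int_{\R^N}\mathsf e\varrho\,dy=\int_B\Big({-}(1+\eps)w_s^2+\eps\,w_s\,y\cdot\nabla w-\frac{\eps'}2\mathsf e\Big)\varrho^3dy+O(\eps^{5/2}).
\end{equation}
We have $\eps|w_s||\nabla w|\varrho^3\le\frac12w_s^2\varrho^3+\frac12\eps^{1/2}|\nabla w|^2$. By \eqref{wstar} and $\varrho(Ry)=R^{-1}z^{-1/2}$, the first two terms on the right of \eqref{weighted} together contribute at most $-c\|\dot v\|_D^2+C\eps^{1/2}$.

Replacing $w$ by $w-w^*$ and changing $y$ into $Ry$ alters the integral of $\mathsf e\varrho^k$ by $O(\eps\sup\varrho^k)$. So, for $k=1,3$,
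\begin{equation}\label{comp}
\int_B\mathsf e\varrho^kdy=\int\Big(\tfrac12\dot v^2+\tfrac12|\nabla_Sv|^2+\tfrac12\omega^2v^2-F(v)\Big)z^{\frac{1-k}2}d\sigma+O(\eps^{1-k/2}).
\end{equation}
In particular $\int\mathsf e\varrho\,dy=\cE+KE_W+O(\eps^{1/2})$.

\emph{Step 2: the term containing $\eps'$.} Since $0\le\eps'\le\eps$, \eqref{E1} will follow once we show that $\int_B\mathsf e\varrho^3dy\ge-C\eps^{-1/2}$. We use \eqref{comp} with $k=3$. The integral of $F(v)/z$ over $\{z\ge\sqrt\eps\}$ is $O(\eps^{-1/2})$. On the remaining set, $v=U+g$ is $o(1)$ in $L^{p+1}$. The H\"older and Sobolev inequalities give
\[
\int_{z<\sqrt\eps}\frac{|v|^{p+1}}z\le o(1)\,\|z^{-1/2}v\|_{L^{p+1}}^2\le o(1)\int\Big(\frac{|\nabla_Sv|^2}z+\frac{v^2}{z^2}\Big).
\]
The gradient term is absorbed by the one in \eqref{comp}. The support of $v$ and Hardy's inequality in the flat ball give $\int z^{-2}v^2d\sigma\lesssim\eps^{-1/2}\int_Bz^{-2}v^2dy\lesssim\eps^{-1/2}$. This proves \eqref{E1}.

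\emph{Step 3: proof of \eqref{E2}.} By \eqref{sys},
\[
\frac d{ds}\la\dot v,g\ra=\la\dot v,\partial_sg\ra-\la\cG\dot v,g\ra+\|\dot v\|^2-Q+\la\cR(g)-J'(U)+\psi_1,g\ra .
\]
Use \eqref{mod}, \eqref{Gbd}, Lemmas~\ref{lemJ} and \ref{lemcoer}, and then \eqref{A}. For a large constant $C_1$ we obtain
\[
\frac d{ds}\big(\la\dot v,g\ra-C_1\cA\big)\le-c\cN+C\big(\|\dot v\|_D^2+|\mu|^{2m+2}+\eps^{1/2}\big).
\]
The quantity in the derivative is $O(\cN)$. Integrate, and add a small multiple of the result to \eqref{E1}. Then \eqref{E2} follows from
\begin{equation}\label{Etwo}
c\cN-C\big(|a|^2+|\mu|^{2m}\big)\le\cE\le C\big(\cN+|\mu|^{2m}\big),
\end{equation}
which is a consequence of \eqref{Eexp} and Lemma~\ref{lemcoer}.
\end{proof}

\section{A uniformly controlled sequence and proof of the existence theorems}\label{sec5}

We work under the hypotheses of Theorem~\ref{thm2}, with $x_0=0$, in case (a) of Section~\ref{sec4}. Let
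\[
\rho(s):=|s|^{-1/(N-4)},\qquad\text{so that}\qquad \int_{-\infty}^s\rho^{2m-2+b}ds'\simeq\rho(s)^b\quad\text{for }b>0 .
\]
Every positive power of $\eps$ is negligible compared with any power of $\rho$. In this section $o(1)$ tends to $0$ as $s\to-\infty$, uniformly in the initial time $s_n\le s$ and in the parameter $\zeta$ below.

\subsection{Initial data}
Fix $\mu^*\in\Sigma_*$, a sequence $s_n\to-\infty$, and $\chi\in C_c^\infty(B)$ equal to $1$ on all the $\Omega_j$. The two functionals in \eqref{a} are linearly independent. So there are pairs $\bs\Theta_j\in C_c^\infty(\R^N)^2$ on which they take the values $a_j^+=1$ and $a_j^-=0$.

For $\zeta=(\zeta_0,\dots,\zeta_K)\in[-2,2]^{K+1}$, let $P^0$ be given by $\xi^0=\ell$ and $\mu^0=c_*(2^{\zeta_0}|s_n|)^{-1/(N-4)}\mu^*$. Let $\wt{\bs\Theta}_j$ be the pair whose rescaling \eqref{resc} at $P^0$ is $\bs\Theta_j$. We prescribe
\[
(v,\dot v)(s_n)=(\chi U(P^0),0)+\rho(s_n)^m\sum_{j=1}^K\zeta_j\wt{\bs\Theta}_j .
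\]
By \eqref{v}, this defines data for \eqref{nlw} at $t_n=e^{s_n}$. The corresponding solution equals $u^*$ for $|x|\ge t$.

Since $\|(1-\chi)U\|_H\lesssim\rho^m$, the decomposition \eqref{orth} satisfies, at $s=s_n$,
\begin{equation}\label{init}
|P-P^0|\lesssim\rho^{m+1},\qquad \cN\lesssim\rho^{2m},\qquad a_j^+=(\zeta_j+o(1))\rho^m,\qquad a_j^-=o(1)\rho^m .
\end{equation}
Here $U(P)-U(P^0)$ contributes only $o(1)\rho^m$ to $a_j^\pm$, because $L\Phi_j^\pm\perp\ker L$.

\subsection{The bootstrap}
Define corrected parameters $\wt P=(\wt\mu,\wt\xi)$ by
\[
\wt P:=P+\Gamma^{-1}\big(\la\dot v,\phi_\alpha\ra+\la\cG g,\phi_\alpha\ra\big)_\alpha .
\]
By \eqref{Gbd} and \eqref{der}, $|\wt P-P|\lesssim\sqrt\cN$. We also set
\[
\tau(s):=\Big(\frac{c_*}{|\wt\mu(s_n)|}\Big)^{N-4}\exp\Big((N-2)(N-4)\kappa\int_{s_n}^s\frac{V(\wt\mu)}{|\wt\mu|^2}ds'\Big),\qquad
\Xi:=\Big(\log_2\frac\tau{|s|},\frac{a_1^+}{\rho^m},\dots,\frac{a_K^+}{\rho^m}\Big).
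\]
The function $\tau$ will be a differentiable substitute for $(c_*/|\mu|)^{N-4}$ with a pointwise controlled derivative. By \eqref{init}, $\Xi(s_n)=\zeta+o(1)$.

Choose $C_0$ so that all entries of $c\mu$ lie in $[2/C_0,C_0/2]$ whenever $c\in[c_*/8,8c_*]$ and $\mu$ is in a fixed small neighbourhood of $\Sigma_*$. This is possible since $\Sigma_*\subset(0,\infty)^K$. The bootstrap assumptions are
\begin{equation}\label{boot}
\cN\le\rho^{5/2},\qquad |\xi-\ell|\le\rho,\qquad C_0^{-1}\rho\le\mu_j\le C_0\rho,\qquad |a_j^-|\le\rho^m .
\end{equation}
They hold strictly at $s_n$ for large $n$.

\begin{proposition}\label{propboot}
There is $s_0<0$ such that the following holds for all large $n$. Suppose that the solution exists, and satisfies \eqref{boot} and $|\Xi|_\infty\le1$, on an interval with left endpoint $s_n$ contained in $[s_n,s_0]$. Then on this interval
\begin{gather}
\Big\|\bs u(t)-\bs u^*(t)-\sum_j\bs W_{\ell_j}[t\nu_j,t\xi_j]\Big\|_\cH=o(1),\label{phys}\\
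\cN\lesssim\rho^{2m},\qquad |\xi-\ell|\lesssim\rho^{3/2},\qquad V(\mu/|\mu|)\le V_*+C\rho^{1/2},\label{impr}\\
|\mu|=c_*\tau^{-\frac1{N-4}}\big(1+O(\rho^{1/2})\big),\qquad \tau'=-1+O(\rho^{1/2}).\label{tau}
\end{gather}
Moreover, the inequalities \eqref{boot} are strict, and $|\Xi_i|'>0$ whenever $|\Xi_i|=1$.
\end{proposition}

\begin{proof}
\emph{Step 1: the energy norm.} Let $\bs h=(h,\dot h)$ be the difference in \eqref{phys}. Recall that $t^{m+1}\partial_tu=w_s-\Lambda w$. By \eqref{boot} and \eqref{exp}, $h=o(1)$ in $L^{p+1}(\R^N)$. For the same reason, $\bs h=o(1)$ in the energy norm on $\{|x|\ge t\}$, and on $\{|x|\le r_*t\}$ for each fixed $r_*<1$. For $r_*$ close to $1$, both $\bs u^*$ and the bubbles are $o(1)$ in the energy norm on the remaining annulus. Therefore
\[
E(\bs u)=E(\bs u^*)+\sum_jE(\bs W_{\ell_j}[1,0])+\tfrac12\|\bs h\|_\cH^2+o(1)\big(1+\|\bs h\|_\cH\big).
\]
At $t_n$ we have $\|\bs h\|_\cH=o(1)$, since $(v,\dot v)(s_n)$ is supported in a fixed compact subset of $B$. Conservation of $E(\bs u)$ and $E(\bs u^*)$ gives \eqref{phys}. In particular, Section~\ref{sec4} applies with a fixed constant $A$.

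\emph{Step 2: the error.} We have $|a|+|\mu|^m\lesssim\rho^m$. From \eqref{E1}, \eqref{Etwo} and \eqref{init}, and then from \eqref{E2}, we obtain
\begin{equation}\label{Nint}
\cN(s)+\int_{s_n}^s\|\dot v\|^2ds'\lesssim\rho^{2m},\qquad \int_{s_n}^s\cN\,ds'\lesssim\rho^{2m}+\rho^4\lesssim\rho^3 .
\end{equation}
In particular $|\wt P-P|\lesssim\rho^m\le\rho^{3/2}$.

\emph{Step 3: the modulation equations.} When we differentiate $\wt P$ using \eqref{sys}, the terms containing $\cG\dot v$ cancel:
\begin{multline*}
\frac d{ds}\big(\la\dot v,\phi_\alpha\ra+\la\cG g,\phi_\alpha\ra\big)=-\la\cG\phi_\beta,\phi_\alpha\ra P_\beta'-\la J'(U+g),\phi_\alpha\ra\\
+\big(\la\dot v,\partial_\beta\phi_\alpha\ra+\la\cG g,\partial_\beta\phi_\alpha\ra\big)P_\beta'+\la\cG\psi_0+\psi_1,\phi_\alpha\ra .
\end{multline*}
By \eqref{Gbd}, \eqref{der} and \eqref{mod}, the second line is $O\big((\cN+\eps^{1/4})/\rho\big)$. We apply Lemma~\ref{lemproj} to the first line and note that $|\nabla V(\mu)-\nabla V(\wt\mu)|\lesssim\rho^{2m-1/2}$. This gives
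\[
\wt P'=\big({-}\kappa\nabla V(\wt\mu),0\big)+\Upsilon,\qquad |\Upsilon|\lesssim\rho^{2m-1/2}+\rho^{1/2}\|\dot v\|+\rho^{-1}\cN .
\]
By Young's inequality,
\[
\rho^{-1}|\Upsilon|\lesssim\rho^{2m-3/2}+\rho^{1/2-2m}\|\dot v\|^2+\rho^{-2}\cN .
\]
Split $[s_n,s]$ into dyadic intervals, on each of which $\rho$ varies by a bounded factor, and use \eqref{Nint}. Summing a geometric series, we get
\begin{equation}\label{Ups}
\int_{s_n}^s\rho^{-1}|\Upsilon|\,ds'\lesssim\rho(s)^{1/2}.
\end{equation}
Thus $|\xi-\ell|\lesssim\rho^{3/2}$.

Let $\hat\mu:=\wt\mu/|\wt\mu|$, and let $\nabla_\top$ be the gradient along the unit sphere. Since $V$ is homogeneous of degree $2m$,
\begin{align*}
V(\hat\mu)'&=-\kappa|\wt\mu|^{2m-2}|\nabla_\top V(\hat\mu)|^2+O(\rho^{-1}|\Upsilon|),\\
(\log|\wt\mu|)'&=-(N-2)\kappa\,V(\wt\mu)/|\wt\mu|^2+O(\rho^{-1}|\Upsilon|).
\end{align*}
The first identity, \eqref{Ups} and $\hat\mu(s_n)=\mu^*+O(\rho(s_n)^{1/2})$ complete the proof of \eqref{impr}. The second identity and \eqref{Ups} give the first part of \eqref{tau}. The second part follows from
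\[
\tau'=(N-2)(N-4)\kappa\,V(\hat\mu)\,\tau|\wt\mu|^{N-4}
\]
and the definition of $c_*$.

\emph{Step 4: strict inequalities.} By \eqref{impr}, \eqref{tau} and $\frac12\le\tau/|s|\le2$, the first three conditions in \eqref{boot} are strict when $|s_0|$ is large. Since $\cN\lesssim\rho^{2m}$, \eqref{eig} gives
\[
\nu_j\big(a_j^\pm/\rho^m\big)'=\pm\beta_j\,a_j^\pm/\rho^m+o(1).
\]
So $|a_j^-|/\rho^m$ cannot reach $1$, and $|\Xi_j|'>0$ when $|\Xi_j|=1$ and $j\ge1$. Finally,
\[
\big(\log(\tau/|s|)\big)'=|s|^{-1}\big(1-|s|/\tau+o(1)\big)
\]
is positive when $\tau=2|s|$ and negative when $\tau=|s|/2$.
\end{proof}

\begin{proposition}\label{propshoot}
For all large $n$ there is $\zeta$ such that the solution exists on $[s_n,s_0]$ and satisfies \eqref{boot} and $|\Xi|_\infty<1$ there.
\end{proposition}

\begin{proof}
As long as $|\Xi|_\infty\le1$, Proposition~\ref{propboot} preserves \eqref{boot}. By \eqref{phys}, the solution then stays close to a compact subset of $\cH$, so it cannot blow up (Lemma~\ref{lemweak}).

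Suppose that the conclusion fails. Then for each $\zeta$ there is a first time $s^*(\zeta)\in[s_n,s_0]$ at which $|\Xi|_\infty\ge1$. By continuity of the flow and the transversality in Proposition~\ref{propboot}, $s^*$ is continuous. So $\zeta\mapsto\Xi(s^*(\zeta))$ is a continuous map on $[-2,2]^{K+1}$ which does not vanish. On the boundary of this cube, $s^*=s_n$ and the map equals $\zeta+o(1)$. This contradicts Brouwer's theorem.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem~\ref{thm2}]
Let $u_n$ be the solution given by Proposition~\ref{propshoot}, and put $T_0=e^{s_0}$. Integrating \eqref{tau} from $s$ to $s_0$, where $\tau(s_0)\le2|s_0|$, gives $\tau/|s|=1+o(1)$. With \eqref{impr} and \eqref{tau}, this shows that
\begin{equation}\label{rate}
\operatorname{dist}\big(\mu^{(n)}(s)/\rho(s),\,c_*\Sigma_*\big)=o(1)
\end{equation}
uniformly in $n$. Since $|\xi-\ell|\ll\nu_j$, we may replace the scale and the centre in \eqref{phys} by $t\mu_j^{(n)}/(\omega\gamma_j)$ and $t\ell_j$.

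By \eqref{mod}, the functions $\mu^{(n)}$ are uniformly Lipschitz, so a subsequence converges locally uniformly to a function $\mu$. By \eqref{phys}, Lemma~\ref{lemweak} applies on every interval $[t_1,T_0]$, provided $T_0$ was chosen small enough. After a diagonal extraction, $\bs u_n(t)\rightharpoonup\bs u(t)$ for all $t\in(0,T_0]$, where $u$ is a solution. The identity $u_n=u^*$ for $|x|\ge t$ and the estimates \eqref{phys} and \eqref{rate} pass to the limit. Since $\bs u^*(t)\to\bs u_0^*$, the theorem holds with $\lambda_j(t)=t\mu_j(\log t)/(\omega\gamma_j)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Consider the finite measure $(|\nabla u_0^*|^2+|u_0^*|^{p+1}+|u_1^*|^2)\,dx$, and fix $d>0$. If $x_0$ is not tame, then $B(x_0,r)$ has measure at least $r^d$ for arbitrarily small $r$. By Vitali's covering lemma, the set of such points has finite $d$-dimensional Hausdorff measure. As $d$ is arbitrary, it has dimension zero.

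For $K=2$ and $G=G(\ell_1,\ell_2)>1$, write
\[
V=(\mu_1^m-\mu_2^m)^2-2(G-1)(\mu_1\mu_2)^m .
\]
On the unit circle, both terms are minimal exactly when $\mu_1=\mu_2$. So $\Sigma_*$ consists of this point, and $V_*=-2^{1-m}(G-1)$. Theorem~\ref{thm2} applies and gives $\lambda_j(t)/\lambda(t)\to1$ for $j=1,2$.
\end{proof}

\section{The necessary condition}\label{sec6}

\begin{proof}[Proof of Theorem~\ref{thm3}]
Assume \eqref{pure}. The energy norm of $\bs u(t_1)$ on $\{|x|>t_1\}$ tends to $0$ as $t_1\to0$. By the small data theory and finite speed of propagation, $u=0$ for $|x|\ge t$. We are therefore in case (b) of Section~\ref{sec4}. Below, $o(1)$ tends to $0$ as $s\to-\infty$, uniformly in $\eps$.

\emph{Step 1: smallness up to the light cone.} Define $P^0(s)$ by $\nu_j^0=\lambda_j/t$ and $\xi_j^0=x_j/(Rt)$. By \eqref{pure} and \eqref{exp}, the pair $(v-U(P^0),\dot v)$ is $o(1)+O(\eps)$ in $H^1\times L^2(\Omega_j)$. In $H\times L^2$ it is $\eps^{-1/4}o(1)+O(\eps)$. So, for each small $\eps$, the decomposition \eqref{orth} exists near $s=-\infty$, and $\limsup_{s\to-\infty}\cN\lesssim\eps^2$.

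The functions $\cL\phi_\alpha$ and the functionals $a_j^\pm$ are concentrated in the balls $\Omega_j$. Hence, as long as $\cN$ stays below a small fixed constant, the local bound gives
\[
\sum_j\frac{|\mu_j-\mu_j^0|+|\xi_j-\xi_j^0|}{\mu_j^0}+|a|\le o(1)+C\eps .
\]
Thus \eqref{E2} yields
\[
\cN(s_2)+\int_{s_1}^{s_2}\cN\,ds\le C\cN(s_1)+(1+s_2-s_1)\,\eta(s_2),
\]
where $\eta$ is nondecreasing and $\eta\le o(1)+C\eps^{1/2}$.

Let $\cN_*(s):=\sup_{s'\le s}\cN(s')$, and let $l\ge1$ and $s'\le s$. Applying the inequality on $[s'-l,s']$, we find $s_1$ in this interval with $\cN(s_1)\le C\cN_*(s)/l+2\eta(s)$. Applying it again on $[s_1,s']$, we get
\[
\cN_*(s)\le C^2\cN_*(s)/l+C_l\,\eta(s).
\]
Take $l=2C^2$. By a continuity argument, $\cN\le o(1)+C\eps^{1/2}$ on an interval $(-\infty,s_0]$ which does not depend on $\eps$.

\emph{Step 2: the limit $\eps\to0$.} Fix $s\le s_0$. Then $(v,\dot v)$ converges weakly to $(w,w_s)$ in $H\times L^2$. The norms converge as well, by the computation leading to \eqref{comp} and monotone convergence. So $P$, $\cN$, $a$, $\cE$ and $\cA$ converge to the corresponding quantities for $(w,w_s)$, for which we keep the same notation. The estimates \eqref{mod}, \eqref{A}, \eqref{Eexp} and \eqref{E1} hold for them with $\eps=0$, in integrated form where derivatives occur. Moreover $\mu_j>0$ and $\cN+|\mu|+|\xi-\ell|=o(1)$. In particular $\cE\to0$ as $s\to-\infty$, and \eqref{E1} gives $\cE\le0$.

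\emph{Step 3: contradiction.} Suppose that $V_*>0$. Then $\cE\le0$, \eqref{Eexp} and Lemma~\ref{lemcoer} imply that $\cN+|\mu|^{2m}\lesssim|a|^2$ near $s=-\infty$. So \eqref{A} gives $\cA'\ge\frac12|a|^2$. Since $\cA\to0$ at $-\infty$, the function $I(s):=\int_{-\infty}^s|a|^2ds'$ satisfies
\[
0<I\le2\cA\lesssim|\mu|\,I' .
\]
By \eqref{mod}, $|\mu|'=o(1)$. Therefore $I/|\mu|^{2m+2}$ is nondecreasing near $-\infty$, and hence bounded there. On the other hand, using $|\mu|'=o(1)$ again,
\[
I(s)\gtrsim\int_{s-|\mu(s)|}^s|\mu|^{2m}ds'\gtrsim|\mu(s)|^{2m+1}.
\]
These two bounds are incompatible as $|\mu|\to0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
For positive bubbles, $V$ is the quadratic form of the matrix $I-(G(\ell_j,\ell_k))$ in the variables $\mu_j^m$. By the Perron--Frobenius theorem, $V_*$ has the sign of $1-\lambda_{\max}$, where $\lambda_{\max}$ is the largest eigenvalue of $(G(\ell_j,\ell_k))$. For two bubbles of opposite signs, clearly $V_*>0$. Theorem~\ref{thm3} gives all the non-existence statements. Existence in (1) follows from Theorem~\ref{thm2} and the computation in the proof of Theorem~\ref{thm1}.

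For (2), suppose that $\mu\in\Sigma_*$ has $\mu_j=0$. Replacing $\mu_j$ by a small $\eta>0$ lowers $V$ by at least $c\eta^{3/2}$, and changes $|\mu|$ by $O(\eta^2)$. This contradicts minimality. So $\Sigma_*\subset(0,\infty)^K$, and Theorem~\ref{thm2} applies.

For (3), take distinct unit vectors $n_j$ and $\ell_j=rn_j$. Then $\lambda_{\max}\to\infty$ as $r\to0$, and $\lambda_{\max}\to0$ as $r\to1$. Let $r_0:=\sup\{r:\lambda_{\max}>1\}$. At $r_0$ we have $V\ge0$, and $V$ vanishes on the unit sphere only at one point, which has positive entries. So $\Sigma_*\subset(0,\infty)^K$ for all nearby velocities, and those with $\lambda_{\max}>1$ form a nonempty open set.
\end{proof}

\appendix

\section{Local theory and weak continuity}\label{app}

We use the Cauchy theory of \cite{KM} for $N=5$ and of \cite{BCLPZ} for $N\ge6$. Let $\mathcal S(I):=L^{2(N+1)/(N-2)}(I\times\R^N)$ and $q:=\frac{2(N+1)}{N-1}$. A solution satisfies $\bs u\in C(I;\cH)$ and, on compact subintervals,
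\[
u\in\mathcal S\cap L^q\dot B^{1/2}_{q,2},\qquad \partial_tu\in L^q\dot B^{-1/2}_{q,2},\qquad f(u)\in L^{q'}\dot B^{1/2}_{q',2}.
\]
(In \cite{KM}, Sobolev spaces replace the Besov spaces.) For each $A$ there is $\eta_0>0$ with the following property. If the data have norm at most $A$ and their free evolution has norm at most $\eta_0$ in $\mathcal S(I)$, then the solution exists on $I$, with the above norms bounded in terms of $A$. Solutions are unique, depend continuously on the data, conserve the energy and propagate with speed at most one. Small data give global solutions with $\sup_t\|\bs u(t)\|_\cH\lesssim\|\bs u(0)\|_\cH$.

The identities obtained by multiplying \eqref{nlw} by $\varphi\,\partial_{t,x}u$ or by $\varphi u$, with $\varphi\in C_c^\infty$, are valid for these solutions. For $\varphi u$ this is immediate. For $\varphi\,\partial_{t,x}u$, let $k_\eta$ be a mollifier in $x$ and write the identity for $k_\eta*u$. The error is the pairing of $k_\eta*f(u)-f(k_\eta*u)$ with $\varphi\,\partial_{t,x}(k_\eta*u)$. The first factor is bounded in $L^{q'}\dot B^{1/2}_{q',2}$ and tends weakly to zero, while the second converges strongly in the dual space. This justifies Step 1 in the proof of Proposition~\ref{propE}, since $w_s$ corresponds to $t\partial_tu+\Lambda u$.

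The next lemma is a variant of \cite[Proposition A.1]{J}.

\begin{lemma}\label{lemweak}
For each $A$ there is $\eta>0$ with the following property. Let $\mathcal K$ be a compact subset of the ball of radius $A$ in $\cH$.
\begin{enumerate}
\item Solutions with data within distance $\eta$ of $\mathcal K$ exist for a time depending only on $\mathcal K$.
\item If solutions $\bs u_n$ on a compact interval stay within distance $\eta$ of $\mathcal K$, then a subsequence converges weakly in $\cH$, at every time, to a solution.
\end{enumerate}
\end{lemma}

\begin{proof}
By compactness, the free evolutions of the elements of $\mathcal K$ are uniformly small in $\mathcal S$ on short intervals. The Strichartz inequality and the local theory give (1), with uniform bounds.

In (2), the Strichartz norms of $u_n$ are therefore bounded on the whole interval. By the equation, the $\bs u_n$ are weakly equicontinuous, so a subsequence converges weakly at every time. By local compactness, $f(u_n)\to f(u)$ in $L^1_{\rm loc}$. The limit thus solves \eqref{nlw} in the sense of distributions and has finite Strichartz norms. It therefore satisfies Duhamel's formula and is continuous with values in $\cH$.
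\end{proof}

\end{document}
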